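\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defin}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{expl}[theor]{Example}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On homomorphisms between baby Verma modules}
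\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Verma, the homomorphisms between two Verma modules form a space of dimension at most one. We show that this fails very badly for baby Verma modules and for Weyl modules, even for regular weights in the stable range: for $\GL_N$ the dimension can exceed $e^{N^2/100}$. The homomorphisms come from a general construction, which attaches one of them to each generator of a divisorial sheaf on a Schubert variety. As a consequence, homomorphism spaces between Specht modules of the symmetric group $S_n$ can have dimension exponential in $n$, in every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

The modular representation theory of a reductive group $G$ becomes periodic far from the walls of the dominant chamber. Jantzen showed in \cite{Ja77} that the composition factors of a Weyl module then follow a generic pattern, which is that of a baby Verma module. Lusztig introduced the periodic module of the affine Hecke algebra in order to describe this pattern, and proved a matching stabilisation property of the affine Kazhdan--Lusztig polynomials (cf.\ \cite{Lu80}). Lanini lifted this property to sheaves on moment graphs in \cite{La15}. Her aim was to treat the periodic situation, which also occurs for affine Kac--Moody algebras at the critical level (cf.\ \cite{AF}), by the methods that work for the category $\cO$ of a complex semisimple Lie algebra.

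This raises the question of how far the analogy with category $\cO$ goes. For composition multiplicities in large characteristic it is very close (cf.\ \cite{AJS}). The other basic fact about Verma modules is that a homomorphism between two of them is unique up to a scalar (cf.\ \cite{Ve}). In this paper we study the corresponding problem for baby Verma modules $\hZ_1(\la)$ and Weyl modules $\Delta(\la)$ in characteristic $p$.

The classical homomorphisms between these modules are attached to affine reflections. They are due to Carter and Lusztig \cite{CL}, Carter and Payne \cite{CP}, Andersen \cite{An80} and Franklin \cite{Fr}. For $\mathrm{SL}_3$ and $p>2$, Cox and Parker \cite{CoP} determined all homomorphisms between Weyl modules, and uniqueness holds. The first Hom-spaces of dimension larger than one between Weyl or Specht modules in odd characteristic were found by Dodge \cite{Do} and Lyle \cite{Ly}, who also proved that the dimension is unbounded. Their large examples are obtained by gluing small ones, which gives a dimension exponential in the number of rows. To our knowledge, no failure of uniqueness was known for regular weights in the stable range, where the analogy with category $\cO$ is strongest. We prove the following.

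\begin{theor}\label{thmA}
There is an integer $N_0$ with the following property. For every $N\geq N_0$ and every prime $p$, the group $G=\GL_N$ in characteristic $p$ has dominant weights $\la,\mu$, with $\la_N=0$ and $\la_1\leq 10pN$, such that
\[
\dim\Hom_{G_1T}(\hZ_1(\mu),\hZ_1(\la))\geq e^{N^2/100}
\quad\text{and}\quad
\dim\Hom_G(\Delta(\mu),\Delta(\la))\geq e^{N^2/100}.
\]
If $p\geq N$, then $\la$ and $\mu$ can be chosen regular. Both inequalities remain true when $\la$ and $\mu$ are translated by $pj\rho$, for all large $j$.
\end{theor}

A baby Verma module has dimension $p^{N(N-1)/2}$. So for fixed $p$ the order $N^2$ of the exponent in the first inequality is optimal. For symmetric groups, gluing copies of a fixed example gives only $e^{O(\sqrt n)}$, whereas we obtain exponential growth.

\begin{cor}\label{corB}
There is an absolute constant $C$ such that, for every prime $p$ and every $n\geq Cp$, there are partitions $\la,\mu$ of $n$ whose Specht modules in characteristic $p$ satisfy
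\[
\dim\Hom_{S_n}(S^\la,S^\mu)\geq e^{n/(1200p)}.
\]
\end{cor}

The reason behind these results is geometric, and applies to all reductive groups, all primes and all weights. To an element $w$ of the Weyl group and a weight $\la$ we attach a rank one reflexive sheaf $\cM(w,\la)$ on the Schubert variety $X_w$. For regular $\la$ it depends only on the alcove of $\la$. Our main result, Theorem \ref{thmMain}, says that the generators of $\cM(w,\la)$ at the base point give linearly independent homomorphisms into $\hZ_1(\la)$, and that a global version holds for Weyl modules. For $\la=-2\rho$ and $p$ at least the Coxeter number, $\cM(w,\la)$ is the canonical sheaf. Thus homomorphisms between baby Verma modules detect the failure of Schubert varieties to be Gorenstein.

The proof relies on the Frobenius splitting of Schubert varieties, due to Mehta and Ramanathan \cite{MR}. The idea of looking at canonical sheaves was suggested by the localisation theory of \cite{BMR}, in which baby Verma modules correspond to skyscraper sheaves, and by the description of the intertwining functors in \cite{BR}. No result of these two papers is used.

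All our estimates are lower bounds, and we do not determine the Hom-spaces completely. We also do not prove the analogous statements for quantum groups or at the critical level.

Section 2 fixes the notation. In Section 3 we collect the facts on Schubert varieties that we need, and define $\cM(w,\la)$. Section 4 contains the statement of the main result and works out the case of $\mathrm{SL}_2$. The general case is proved in Section 5. In Section 6 we apply it to determinantal Schubert varieties, where the bounds become Kostka numbers and Littlewood--Richardson coefficients. These are estimated in Section 7, which proves Theorem \ref{thmA} and Corollary \ref{corB}.

\section{Reductive groups and Frobenius kernels}

Our reference for this section is \cite[Part II, Chapters 2 and 9]{Ja}.

\subsection{Basic notation}
Let $\kk$ be an algebraically closed field of characteristic $p>0$. We fix $r\geq1$ and put $q=p^r$. Let $G$ be a connected reductive group over $\kk$ with simply connected derived subgroup. Let $T\subset B$ be a maximal torus and a Borel subgroup, with $B$ corresponding to the negative roots. We write $X(T)$ for the weight lattice, $\Phi^+$ for the positive roots, $W$ for the Weyl group and $h$ for the Coxeter number.

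Fix $\rho\in X(T)$ with $\langle\rho,\al^\vee\rangle=1$ for all simple roots $\al$, and set $w\cdot\la=w(\la+\rho)-\rho$. A weight $\la$ is \emph{regular} if $p\nmid\langle\la+\rho,\beta^\vee\rangle$ for all roots $\beta$.

Let $X=G/B$, with base point $o$, and let $\m$ be the maximal ideal of $\cO_{X,o}$. We denote by $\cL(\la)$ the $G$-equivariant line bundle whose fibre at $o$ is the $B$-module $\kk_\la$.

\subsection{Weyl modules and baby Verma modules}
Put $\nabla(\la)=H^0(X,\cL(\la))$. The Weyl module $\Delta(\la)$ is its contravariant dual. Both are zero unless $\la$ is dominant.

Let $G_r$ and $B_r$ be the $r$-th Frobenius kernels, and let $\m^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $\m$. The module
\[
\hZ'_r(\la)=\operatorname{Ind}_B^{G_rB}\kk_\la=\cL(\la)_o/\m^{[q]}\cL(\la)_o
\]
is the space of sections of $\cL(\la)$ on the subscheme $G_rB/B$ of $X$. As a $G_rT$-module it is $\operatorname{Ind}_{B_rT}^{G_rT}\kk_\la$, and its contravariant dual is the baby Verma module $\hZ_r(\la)$. Duality and Frobenius reciprocity give
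\begin{align}
\Hom_{G_rT}(\hZ_r(\mu),\hZ_r(\la))&\cong\Hom_{B_rT}(\hZ'_r(\la),\kk_\mu),\label{eqZ}\\
\Hom_G(\Delta(\mu),\Delta(\la))&\cong\Hom_G(\nabla(\la),\nabla(\mu))\cong\Hom_B(\nabla(\la),\kk_\mu).\label{eqD}
\end{align}
To construct homomorphisms is therefore to construct semi-invariant linear forms on spaces of sections.

\subsection{Frobenius twists}
For a rational $B$-module $M$ we put $M^{(r)}=\kk\otimes_\kk M$, where the left factor is a $\kk$-algebra through $c\mapsto c^q$. Thus $1\otimes cv=c^q\otimes v$. This is a rational $B$-module on which $B_r$ acts trivially, and its weights are $q$ times those of $M$.

\section{Schubert varieties}

For $w\in W$ let $X_w$ be the closure of the cell $C_w=BwB/B$, and let $K$ be its function field. Put
\[
\Phi_w=\{\beta\in\Phi^+\mid \ell(ws_\beta)=\ell(w)-1\},\qquad D_\beta=X_{ws_\beta}\quad(\beta\in\Phi_w).
\]
The $D_\beta$ are the irreducible components of $X_w\setminus C_w$, and we call them the boundary divisors. We use the following known facts.
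\begin{itemize}
\item[(S1)] $X_w$ is normal (cf.\ \cite[Theorem 3.2.2]{BK}).
\item[(S2)] For dominant $\la$, the restriction $\nabla(\la)\to H^0(X_w,\cL(\la))$ is surjective (cf.\ \cite[Theorem 3.1.2]{BK}).
\item[(S3)] $X_w$ is Frobenius split compatibly with all $D_\beta$ (cf.\ \cite{MR}, \cite[Theorem 2.2.5]{BK}). Iterating, we get an additive endomorphism $\varphi$ of $\cO_{X_w}$ with $\varphi(f^qg)=f\varphi(g)$ and $\varphi(1)=1$, which preserves the ideal of each $D_\beta$.
\item[(S4)] The canonical sheaf of $X_w$ is isomorphic to $\cL(-\rho)\otimes\cO(-\sum_{\beta\in\Phi_w}D_\beta)$ (cf.\ \cite[Theorem 4.2]{Ra}).
\end{itemize}

\subsection{Semi-invariant sections}
The cell $C_w$ is an affine space. Hence $\cL(\la)$ has a nowhere vanishing section $\sigma_\la$ on $C_w$, and $C_w$ has a nowhere vanishing volume form $\eta$. Both are unique up to a scalar, so they are semi-invariant under $B$.

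Their weights can be read off at the fixed point $wB$. The weight of $\sigma_\la$ is $w\la$. The tangent weights of $C_w$ at $wB$ are the negative roots in $w\Phi^+$, whose sum is $w\rho-\rho$. So the weight of $\eta$ is $\rho-w\rho$. By Chevalley's formula and (S4), their divisors on $X_w$ are
\begin{equation}\label{eqdiv}
\dv\sigma_\la=\sum_{\beta\in\Phi_w}\langle\la,\beta^\vee\rangle D_\beta,\qquad
\dv\eta=-\sum_{\beta\in\Phi_w}\big(\langle\rho,\beta^\vee\rangle+1\big)D_\beta .
\end{equation}

\subsection{The trace map}
Let $\Tr$ be the $r$-th iterate of the Cartier operator on rational top forms on $X_w$ (cf.\ \cite[\S1.3]{BK}). It is additive, it satisfies $\Tr(f^q\theta)=f\Tr(\theta)$ for $f\in K$, and it commutes with automorphisms of $X_w$. Let $t_1,\dots,t_\ell$ be local coordinates at a smooth point, and write $dt/t=\bigwedge_i dt_i/t_i$. Then
\[
\Tr\big(t_1^{a_1}\cdots t_\ell^{a_\ell}\,dt/t\big)=
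\begin{cases}
t_1^{a_1/q}\cdots t_\ell^{a_\ell/q}\,dt/t&\text{if $q$ divides every $a_i$},\\
0&\text{otherwise.}
\end{cases}
\]
Every additive map $\psi:K\to K$ with $\psi(f^qg)=f\psi(g)$ has the form $g\mapsto\Tr(gu\eta)/\eta$ for a unique $u\in K$. Indeed, these maps form the dual of $K$ over $K^q$, which is one-dimensional over $K$.

\begin{lem}\label{lemord}
Let $D\subset X_w$ be a prime divisor and $j\in\ZZ$. Then $\Tr$ maps the forms with $\ord_D\geq j$ onto the forms with $\ord_D\geq\lfloor j/q\rfloor$.
\end{lem}
\begin{proof}
Choose coordinates at a general point of $D$, with $t_1$ an equation of $D$. Let $A$ be the local ring of $X_w$ along $D$. The forms of order at least $j$ have a basis over $A^q$ consisting of the $t_1^{a_1}\cdots t_\ell^{a_\ell}\,dt/t$ with $j<a_1\leq j+q$ and $0<a_i\leq q$ for $i>1$. Exactly one of these has nonzero trace. That trace has order $\lceil(j+1)/q\rceil-1=\lfloor j/q\rfloor$.
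\end{proof}

\subsection{The sheaves $\cM(w,\la)$}

\begin{defin}\label{defM}
For $w\in W$ and $\la\in X(T)$ we set
\[
D(w,\la)=\sum_{\beta\in\Phi_w}\left(\left\lfloor\frac{\langle\la+\rho,\beta^\vee\rangle}{q}\right\rfloor-\langle\rho,\beta^\vee\rangle\right)D_\beta,
\qquad \cM(w,\la)=\cO_{X_w}(D(w,\la)).
\]
We denote by $M(w,\la)=\cM(w,\la)_o/\m\,\cM(w,\la)_o$ the fibre at the base point.
\end{defin}

We regard $\cM(w,\la)$ as a sheaf of rational functions, with the natural action of $B$. The fibre $M(w,\la)$ is a nonzero finite-dimensional $B$-module. The divisor $D(w,\la)$ is in general not Cartier, and then $\dim M(w,\la)>1$.

\section{Statement of the main result and the subgeneric case}

\begin{theor}\label{thmMain}
Let $w\in W$ and $\la\in X(T)$, and put $\chi=w\cdot\la+q(\rho-w\rho)$. There is a surjection of $B$-modules
\[
\hZ'_r(\la)\longrightarrow M(w,\la)^{(r)}\otimes\kk_\chi .
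\]
If $\la$ is dominant, there is also a surjection of $B$-modules
\[
\nabla(\la)\longrightarrow H^0(X_w,\cM(w,\la))^{(r)}\otimes\kk_\chi .
\]
Consequently, for $\nu\in X(T)$ and $\mu=\chi+q\nu$, we have
\begin{itemize}
\item[(i)] $\dim\Hom_{G_rT}(\hZ_r(\mu),\hZ_r(\la))\geq\dim M(w,\la)_\nu$;
\item[(ii)] $\dim\Hom_G(\Delta(\mu),\Delta(\la))\geq\dim\Hom_B\big(H^0(X_w,\cM(w,\la)),\kk_\nu\big)$, if $\la$ is dominant.
\end{itemize}
\end{theor}

\begin{cor}\label{corGor}
Let $r=1$, $p\geq h$ and $\la=-2\rho$. Then $\dim\Hom_{G_1}(\hZ_1(w\cdot\la),\hZ_1(\la))$ is at least the minimal number of generators of the canonical module of $X_w$ at $o$.
\end{cor}
\begin{proof}
All the floors in Definition \ref{defM} are equal to $-1$, so $D(w,\la)=\dv\eta$. The space of $G_1$-homomorphisms is the direct sum of the spaces $\Hom_{G_1T}(\hZ_1(w\cdot\la+p\nu),\hZ_1(\la))$ over $\nu\in X(T)$. Now apply (i).
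\end{proof}

Schubert varieties are Cohen--Macaulay, and their non-Gorenstein locus is closed and $B$-stable. So the dimension in Corollary \ref{corGor} exceeds one whenever $X_w$ is not Gorenstein. In type $A$ these $w$ are classified in \cite{WY}.

\subsection{The subgeneric case}
Let $G=\mathrm{SL}_2$, with positive root $\al$, and let $w=s_\al$. Then $X_w=\mathbb P^1$. The cell $C_w$ has a coordinate $x$ of weight $\al$, and $o$ is the point $x=\infty$. Write $\langle\la+\rho,\al^\vee\rangle=qb+c$ with $0\leq c<q$. Then $D(w,\la)=(b-1)\,o$, so $M(w,\la)$ is spanned by the class of $x^{b-1}$. The corresponding weight is
\[
\mu=s_\al\cdot\la+q\al+q(b-1)\al=\la-c\al .
\]
We recover the familiar homomorphism $\hZ_r(\la-c\al)\to\hZ_r(\la)$ and, if $b\geq1$, the homomorphism $\Delta(\la-c\al)\to\Delta(\la)$. Both surjections of Theorem \ref{thmMain} are induced by the map which sends $x^j\sigma_\la$ to $x^{(j+1)/q-1}$ if $q$ divides $j+1$, and to zero otherwise. This is the trace map, and it is the trace map that generalises.

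\section{General case}

We fix $w$ and $\la$ and write $\cM=\cM(w,\la)$. For $\beta\in\Phi_w$ we abbreviate $a_\beta=\langle\la+\rho,\beta^\vee\rangle$ and $\rho_\beta=\langle\rho,\beta^\vee\rangle$. By (S1), the sections of $\cM$ over an open set are the rational functions $g$ satisfying
\begin{equation}\label{eqM}
\ord_{D_\beta}g\geq\rho_\beta-\lfloor a_\beta/q\rfloor\ \text{ for $\beta\in\Phi_w$},\qquad \ord_Dg\geq0\ \text{ for all other $D$},
\end{equation}
where only the prime divisors meeting the open set are considered.

For a rational section $\sigma$ of $\cL(\la)$ on $X_w$ we define
\[
\Theta(\sigma)=\Tr\Big(\frac{\sigma}{\sigma_\la}\,\eta\Big)\Big/\eta\ \in K .
\]
The map $\Theta$ is additive and satisfies $\Theta(f^q\sigma)=f\Theta(\sigma)$.

\subsection{Regularity and equivariance}

\begin{lem}\label{lemreg}
The map $\Theta$ sends $\cL(\la)|_{X_w}$ into $\cM$.
\end{lem}
\begin{proof}
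Let $\sigma$ be a local section and put $\theta=(\sigma/\sigma_\la)\eta$. Along a prime divisor meeting $C_w$, both $\sigma_\la$ and $\eta$ have order zero. So $\Theta(\sigma)$ is regular there by Lemma \ref{lemord}.

Along $D_\beta$, formula \eqref{eqdiv} gives $\ord\theta\geq-a_\beta-1$. By Lemma \ref{lemord},
\[
\ord\Tr(\theta)\geq\left\lfloor\frac{-a_\beta-1}{q}\right\rfloor=-\left\lfloor\frac{a_\beta}{q}\right\rfloor-1 .
\]
Dividing by $\eta$ adds $\rho_\beta+1$ to the order, and we obtain \eqref{eqM}.
\end{proof}

\begin{lem}\label{lemeq}
The map $\sigma\mapsto1\otimes\Theta(\sigma)$ is $\kk$-linear. For $b\in B(\kk)$ it satisfies
\[
1\otimes\Theta(b\sigma)=\chi(b)\cdot\big(1\otimes b\,\Theta(\sigma)\big).
\]
\end{lem}
\begin{proof}
Linearity follows from $\Theta(c\sigma)=c^{1/q}\Theta(\sigma)$ for $c\in\kk$. Since $\eta/\sigma_\la$ has weight $\rho-w\rho-w\la=-(w\cdot\la)$, we have
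\[
\frac{b\sigma}{\sigma_\la}\,\eta=(w\cdot\la)(b)\cdot b\Big(\frac{\sigma}{\sigma_\la}\,\eta\Big).
\]
Apply $\Tr$, which commutes with $b$, and use $b\eta=(\rho-w\rho)(b)\,\eta$. This gives
\[
\Theta(b\sigma)=(w\cdot\la)(b)^{1/q}\,(\rho-w\rho)(b)\cdot b\,\Theta(\sigma).
\]
Moving the scalar across the tensor sign raises it to the $q$-th power, which gives $\chi(b)$.
\end{proof}

\subsection{Surjectivity}
The linear independence of our homomorphisms comes from the next statement. The section constructed in its proof is in general not $B$-equivariant, but this is not needed.

\begin{prop}\label{propsplit}
There is a map of sheaves of abelian groups $\Psi:\cM\to\cL(\la)|_{X_w}$ such that $\Theta\circ\Psi$ is the identity.
\end{prop}
\begin{proof}
Extend the splitting $\varphi$ of (S3) to $K$, and write $\varphi(g)=\Tr(gu\eta)/\eta$ with $u\in K^\times$. We first bound the poles of $u$, using the surjectivity in Lemma \ref{lemord}.

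Let $D$ be a prime divisor meeting $C_w$. Since $\varphi$ preserves the local ring along $D$, we have $\lfloor(\ord_Du)/q\rfloor\geq0$. Hence $\ord_Du\geq0$.

Now let $D=D_\beta$, so that $\ord\eta=-\rho_\beta-1$. If $g$ runs through the functions of order at least $1$, then $gu\eta$ runs through the forms of order at least $\ord u-\rho_\beta$. Since $\varphi$ preserves the ideal of $D_\beta$, the traces of these forms have order at least $1+\ord\eta=-\rho_\beta$. Therefore $\lfloor(\ord u-\rho_\beta)/q\rfloor\geq-\rho_\beta$, that is
\[
\ord_{D_\beta}u\geq-(q-1)\rho_\beta .
\]

Define $\Psi(g)=g^qu\,\sigma_\la$. If $g$ is a local section of $\cM$, then $\Psi(g)$ is regular along the divisors meeting $C_w$. Along $D_\beta$, by \eqref{eqdiv} and \eqref{eqM},
\[
\ord\Psi(g)\geq q\big(\rho_\beta-\lfloor a_\beta/q\rfloor\big)-(q-1)\rho_\beta+\langle\la,\beta^\vee\rangle=a_\beta-q\lfloor a_\beta/q\rfloor\geq0 .
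\]
As $X_w$ is normal, $\Psi(g)$ is a regular section. Finally, $\Theta(\Psi(g))=\varphi(g^q)=g\,\varphi(1)=g$.
\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}
Restriction to $X_w$ followed by $\Theta$ defines a map $\cL(\la)_o\to\cM_o$, which is surjective by Proposition \ref{propsplit}. It sends $\m^{[q]}\cL(\la)_o$ into $\m\cM_o$, and so induces a surjection
\[
\hZ'_r(\la)\longrightarrow M(w,\la)^{(r)}\otimes\kk_\chi .
\]
If $\la$ is dominant, then (S2) and Proposition \ref{propsplit} give in the same way a surjection $\nabla(\la)\to H^0(X_w,\cM)^{(r)}\otimes\kk_\chi$.

By Lemma \ref{lemeq}, both maps are linear and commute with $B(\kk)$. All four modules are rational and $B$ is reduced. Hence the maps are homomorphisms for the group scheme $B$, and in particular for $B_rT$.

The group $B_r$ acts trivially on $M(w,\la)^{(r)}$. So, as a $B_rT$-module, $M(w,\la)^{(r)}\otimes\kk_\chi$ is a direct sum of characters, in which $\kk_{\chi+q\nu}$ occurs $\dim M(w,\la)_\nu$ times. Together with \eqref{eqZ}, this proves (i).

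Similarly, linearly independent $B$-homomorphisms $H^0(X_w,\cM)\to\kk_\nu$ give linearly independent $B$-homomorphisms $H^0(X_w,\cM)^{(r)}\otimes\kk_\chi\to\kk_\mu$. Composing with the second surjection and using \eqref{eqD}, we get (ii).\qed

\section{Determinantal Schubert varieties}

From now on $G=\GL(V)$, where $V$ has basis $e_1,\dots,e_N$, and $B$ is the group of lower triangular matrices. We write weights as vectors in $\ZZ^N$ and identify roots with coroots. We put $\al_i=\varepsilon_i-\varepsilon_{i+1}$ and $\rho=(N-1,\dots,1,0)$. The points of $X$ are the flags $F_1\subset\dots\subset F_N=V$. At the fixed point $wB$, the space $F_{N-j}$ is spanned by $e_{w(j+1)},\dots,e_{w(N)}$.

\subsection{The variety and its boundary}
Fix integers $m$ and $d$ with $1\leq d<m$ and $d<N-m$. Let $E$ be the span of $e_{m+1},\dots,e_N$. Let $P\supset B$ be its stabiliser, with Levi subgroup $L=\GL_m\times\GL_{N-m}$. We consider
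\[
Y=\{F_\bullet\in X\mid \text{the map } F_{N-m}\to V/E\text{ has rank at most } d\}.
\]
The locus of rank exactly $d$ comes from a double coset of $P$. Taking the longest permutation in this double coset, we get $Y=X_w$ with
\[
w=(N,\dots,N-d+1,\ \ m,\dots,d+1,\ \ N-d,\dots,m+1,\ \ d,\dots,1)
\]
in one-line notation. Each of the four blocks is decreasing.

Recall that $\varepsilon_i-\varepsilon_j\in\Phi_w$ if and only if $i<j$, $w(i)>w(j)$, and no position between $i$ and $j$ has its value between $w(j)$ and $w(i)$. Hence
\[
\Phi_w=\Pi'\cup\{\gamma\},\qquad \Pi'=\{\al_i\mid i\neq m\}\cup\{\gamma'\},
\]
where $\gamma'=\varepsilon_d-\varepsilon_{m+1}$ and $\gamma=\varepsilon_m-\varepsilon_{N-d+1}$. The set $\Pi'$ is a basis of the root lattice, and
\begin{equation}\label{eqrel}
\gamma=(\gamma'+\al_{m+1}+\dots+\al_{N-d})-(\al_d+\dots+\al_{m-1}).
\end{equation}

Every weight $\la$ can be written as
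\begin{equation}\label{eqla}
\la+\rho=q(\zeta+\rho)+\delta,\qquad\text{with }\zeta,\delta\in\ZZ^N\text{ and }0\leq\langle\delta,\beta\rangle<q\text{ for all }\beta\in\Pi'.
\end{equation}
Put $a=\lfloor\langle\delta,\gamma\rangle/q\rfloor$. Then Definition \ref{defM} and \eqref{eqdiv} give
\begin{equation}\label{eqDw}
D(w,\la)=\dv\sigma_\zeta+aD_\gamma .
\end{equation}

\subsection{A small resolution}
Let $\Gr$ be the Grassmannian of $d$-dimensional subspaces $S\subset V/E$. Let $\cO(1)$ be the line bundle on $\Gr$ with fibre $\det((V/E)/S)$. Define
\[
\widetilde Y=\{(S,F_\bullet)\in\Gr\times X\mid \text{the image of }F_{N-m}\text{ in }V/E\text{ is contained in }S\}.
\]
The projection $\widetilde Y\to\Gr$ is a locally trivial fibration with smooth irreducible fibres. The projection $\pi:\widetilde Y\to Y$ is $B$-equivariant, and it is an isomorphism over the locus of rank $d$. In $\widetilde Y$ the complement of this locus has codimension $N-m-d+1\geq2$. So $Y$ and $\widetilde Y$ have the same prime divisors.

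Put $\tau=\varepsilon_{d+1}+\dots+\varepsilon_m$.

\begin{lem}\label{lemres}
There is a $B$-equivariant isomorphism
\[
\cM(w,\la)\cong\pi_*\big((\cO(a)\boxtimes\cL(\zeta))|_{\widetilde Y}\big)\otimes\kk_{-a\tau-w\zeta}.
\]
\end{lem}
\begin{proof}
The vector $e_{d+1}\wedge\dots\wedge e_m$ defines a section $t$ of $\cO(1)$, which is $B$-semi-invariant of weight $\tau$. Its divisor on $\Gr$ is the Schubert divisor. Its pullback to $\widetilde Y$ is therefore a $B$-stable prime divisor with multiplicity one, and so it is one of the $D_\beta$.

At the fixed point $ws_\gamma B$, the image of $F_{N-m}$ in $V/E$ is spanned by $e_1,\dots,e_{d-1},e_{d+1}$. It has dimension $d$, and $t$ vanishes there. So $t$ vanishes on the cell of $ws_\gamma$, and $\dv t=D_\gamma$.

By \eqref{eqDw}, the rational section $t^a\sigma_\zeta$ of $\cO(a)\boxtimes\cL(\zeta)$ has divisor $D(w,\la)$ on $\widetilde Y$. Its weight is $a\tau+w\zeta$. Since $Y$ and $\widetilde Y$ are normal and have the same prime divisors, multiplication by $t^a\sigma_\zeta$ is the required isomorphism.
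\end{proof}

\subsection{Kostka numbers and Littlewood--Richardson coefficients}
Assume that $a\geq0$. Then $H=H^0(\Gr,\cO(a))$ is the dual Weyl module of $\GL_m$ whose highest weight is the rectangular partition $(a^{m-d})$. For $\xi\in\ZZ^m\subset\ZZ^N$, the dimension of the $\xi$-weight space of $H$ is the Kostka number, which we denote by $K_\xi$.

For dominant $\zeta$, put $\zeta'=(\zeta_1,\dots,\zeta_m)$. We denote by $c_\xi$ the multiplicity of the irreducible $\GL_m(\CC)$-module of highest weight $\zeta'+\xi$ in the tensor product of those of highest weights $(a^{m-d})$ and $\zeta'$. By the Littlewood--Richardson rule, $c_\xi\leq K_\xi$, with equality if $\langle\zeta,\al_i\rangle\geq a$ for all $i<m$.

\begin{theor}\label{thmdet}
Write $\la$ as in \eqref{eqla} and assume that $a\geq0$. For $\xi\in\ZZ^m$ put
\[
\mu=\la+w\delta-\delta+q(\xi-a\tau).
\]
Then $\mu\in w\cdot\la+qX(T)$, and
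\begin{itemize}
\item[(i)] $\dim\Hom_{G_rT}(\hZ_r(\mu),\hZ_r(\la))\geq K_\xi$;
\item[(ii)] $\dim\Hom_G(\Delta(\mu),\Delta(\la))\geq c_\xi$, if $\la$ and $\zeta$ are dominant.
\end{itemize}
\end{theor}
\begin{proof}
By \eqref{eqla} we have $\chi=w\delta-\rho+q(\rho+w\zeta)$. Hence $\mu=\chi+q\nu$ with $\nu=\xi+\zeta-a\tau-w\zeta$.

(i) The fibre $\pi^{-1}(o)$ is $\Gr\times\{o\}$. By Lemma \ref{lemres}, restriction to this fibre gives a map of $B$-modules
\[
M(w,\la)\longrightarrow H\otimes\kk_\zeta\otimes\kk_{-a\tau-w\zeta}.
\]
It is surjective, because the product of an element of $H$ with a local generator of $\cL(\zeta)$ at $o$ is a local section of $\cM(w,\la)$. So $\dim M(w,\la)_\nu\geq K_\xi$, and we apply Theorem \ref{thmMain}(i).

(ii) The condition $F_{N-m}=E$ cuts out the subvariety $\Gr\times P/B$ of $\widetilde Y$. Put $\nabla_L(\zeta)=H^0(P/B,\cL(\zeta))$, and consider the restriction maps
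\[
H\otimes\nabla(\zeta)\longrightarrow H^0(\widetilde Y,\cO(a)\boxtimes\cL(\zeta))\longrightarrow H\otimes\nabla_L(\zeta).
\]
Their composition is surjective by (S2). Therefore $H^0(Y,\cM(w,\la))$ surjects onto $H\otimes\nabla_L(\zeta)\otimes\kk_{-a\tau-w\zeta}$. The unipotent radical of $P$ acts trivially on this quotient. By Theorem \ref{thmMain}(ii), it remains to check that
\[
\dim\Hom_{B\cap L}(H\otimes\nabla_L(\zeta),\kk_{\zeta+\xi})\geq c_\xi .
\]
The dual of $H\otimes\nabla_L(\zeta)$ is the reduction modulo $p$ of a tensor product of two integral Weyl modules. The space above consists of its vectors of weight $-\zeta-\xi$ which are killed by all divided powers of the negative root vectors of $L$. This is a linear system with integer coefficients. Over $\CC$ its solution space has dimension $c_\xi$, and this dimension cannot decrease modulo $p$.
\end{proof}

\subsection{Two choices of weights}\label{secchoice}
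Let $r=1$, so that $q=p$. As $\Pi'$ is a basis of the root lattice, we may prescribe the values of $\delta$ on $\Pi'$ freely. In \eqref{eqrel} there are $N-m-d+1$ terms with positive sign and $m-d$ terms with negative sign.

\smallskip
\noindent(A) Suppose that $N-m\geq3d$. Let $\delta$ take the value $1$ on $d$ of the positive terms, the value $p-1$ on another $d$ of them, and the value $0$ on the rest of $\Pi'$. Then $\langle\delta,\gamma\rangle=pd$, so $a=d$. This choice is available for every $p$.

\smallskip
\noindent(B) Suppose that $p\geq N$. Let $\langle\delta,\beta\rangle=p-\langle\rho,\beta\rangle$ for all $\beta\in\Pi'$. Then $\langle\delta,\gamma\rangle=p(N-2m+1)-\langle\rho,\gamma\rangle$, so $a=N-2m$. Moreover $\langle\la+\rho,\beta\rangle\equiv-\langle\rho,\beta\rangle$ modulo $p$ for every root $\beta$. Hence $\la$ is regular, and so is $\mu\in w\cdot\la+pX(T)$.

\begin{expl}
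Let $N=10$, $m=4$, $d=2$ and $p\geq11$, so that $w=(10,9,4,3,8,7,6,5,2,1)$. The weight $\la=-2\rho$ is of type (B), with
\[
\delta=p\,(7,6,5,4,5,4,3,2,1,0)-\rho\qquad\text{and}\qquad a=2 .
\]
There are two standard tableaux of shape $(2,2)$. Taking $\xi=(1,1,1,1)$, we find two linearly independent homomorphisms $\hZ_1(\mu)\to\hZ_1(-2\rho)$ for
\[
\mu=w\cdot(-2\rho)+p\,(-6,-4,-2,0,-3,-1,1,3,5,7).
\]
\end{expl}

\section{Growth of the homomorphism spaces}

\subsection{An estimate}

\begin{lem}\label{lemLR}
Let $m=2d$ and $a\geq d$. Let $\zeta$ be dominant, with $\langle\zeta,\al_i\rangle=19$ for all $i<m$. Then there is $\xi\in\ZZ^m$ such that
\[
c_\xi\geq(3/2)^{d^2}\,e^{-am/20}\,(a+1)^{-m}.
\]
\end{lem}
\begin{proof}
Write $\dim(\kappa)$ for the dimension of the irreducible $\GL_m(\CC)$-module of highest weight $\kappa$. By Weyl's formula,
\[
\dim H=\prod_{i\leq d<j\leq2d}\frac{a+j-i}{j-i}\geq(3/2)^{d^2}.
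\]
If $c_\xi\neq0$, then $\xi$ is a weight of $H$, so $0\leq\xi_i\leq a$ for all $i$. Weyl's formula and the inequality $1+x\leq e^x$ give
\[
\frac{\dim(\zeta'+\xi)}{\dim(\zeta')}=\prod_{i<j}\Big(1+\frac{\xi_i-\xi_j}{20(j-i)}\Big)\leq\exp\Big(\frac1{20}\sum_{s=1}^{m-1}\frac1s\sum_{i=1}^{m-s}(\xi_i-\xi_{i+s})\Big).
\]
The inner sum equals the sum of the first $s$ entries of $\xi$ minus the sum of the last $s$ entries, so it is at most $sa$. Hence the ratio is at most $e^{am/20}$.

Since $\sum_\xi c_\xi\dim(\zeta'+\xi)=\dim H\cdot\dim(\zeta')$, we obtain $\sum_\xi c_\xi\geq(3/2)^{d^2}e^{-am/20}$. This sum has at most $(a+1)^m$ nonzero terms.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Let $r=1$, $d=\lfloor N/5\rfloor$ and $m=2d$, so that $N-m\geq3d$. We choose $\delta$ as in \S\ref{secchoice}, using (A) if $p<N$ and (B) if $p\geq N$. In both cases $d\leq a\leq d+4$. We choose $\zeta$ with
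\[
\langle\zeta,\al_i\rangle=19\ \ (i<m),\qquad\langle\zeta,\al_m\rangle=d,\qquad\langle\zeta,\al_i\rangle=0\ \ (i>m),
\]
and define $\la$ by \eqref{eqla}. Then
\[
\langle\la,\al_i\rangle=p\langle\zeta,\al_i\rangle+p-1+\langle\delta,\al_i\rangle .
\]
For $i\neq m$ we have $0\leq\langle\delta,\al_i\rangle<p$. From $\al_m=\gamma'-(\al_d+\dots+\al_{m-1})$ we get $-dp\leq\langle\delta,\al_m\rangle<p$. Hence $\la$ is dominant, and
\[
\la_1-\la_N\leq p(19m+d)+2pN\leq10pN .
\]
After adding a multiple of $(1,\dots,1)$ to $\delta$, we may assume that $\la_N=0$.

Take $\xi$ as in Lemma \ref{lemLR} and $\mu$ as in Theorem \ref{thmdet}. Both Hom-spaces have dimension at least $c_\xi$, since $K_\xi\geq c_\xi$. In particular $\Delta(\mu)\neq0$, so $\mu$ is dominant. Moreover
\[
\log c_\xi\geq\Big(\log\frac32-\frac1{10}\Big)d^2-O(d\log d),
\]
with an implied constant independent of $p$. As $(\log\frac32-\frac1{10})/25>0.012$, we have $c_\xi\geq e^{N^2/100}$ for all $N$ beyond an absolute bound $N_0$. If $p\geq N$, then $\la$ and $\mu$ are regular by (B).

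Finally, replacing $\zeta$ by $\zeta+j\rho$ translates both $\la$ and $\mu$ by $pj\rho$. For $j\geq a$ the Littlewood--Richardson coefficient in Theorem \ref{thmdet}(ii) becomes $K_\xi$, so both inequalities persist.\qed

\begin{rem}
The module $\hZ_1(\mu)$ has a simple head $\widehat L_1(\mu)$. So the multiplicity $[\hZ_1(\la):\widehat L_1(\mu)]$ is also at least $e^{N^2/100}$. For regular weights and $p$ large with respect to $N$, these multiplicities are the values at $1$ of Lusztig's periodic polynomials (cf.\ \cite{AJS}). The same lower bound therefore holds for the largest of these values in type $\widetilde A_{N-1}$.
\end{rem}

\subsection{Proof of Corollary \ref{corB}}
Put $N=\lfloor\sqrt{n/(11p)}\rfloor$. If $n/p$ is larger than a suitable absolute constant, then $N\geq\max(N_0,10)$ and $N^2\geq n/(12p)$. Take $\la$ and $\mu$ from Theorem \ref{thmA}. The weight $\mu$ is a dominant weight of $\Delta(\la)$. So $\la$ and $\mu$ are partitions of the same integer $n'\leq10pN^2$, and $\mu_1\leq\la_1$.

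We have $n-n'\geq pN^2\geq\la_1$. Adding a first row of length $n-n'$ to $\la$ and to $\mu$ therefore gives partitions $\la^+$ and $\mu^+$ of $n$. We regard them as dominant weights of $\GL_n$, and consider the Levi subgroup $L'=\GL_1\times\GL_N\times\GL_{n-N-1}$. By (S2), the restriction $\nabla(\la^+)\to\nabla_{L'}(\la^+)$ is a surjection of modules for the Borel subgroup of $\GL_n$. So \eqref{eqD} gives
\[
\dim\Hom_{\GL_n}(\nabla(\la^+),\nabla(\mu^+))\geq\dim\Hom_{\GL_N}(\nabla(\la),\nabla(\mu))\geq e^{N^2/100}\geq e^{n/(1200p)}.
\]

The $(1^n)$-weight spaces of $\nabla(\la^+)$ and $\nabla(\mu^+)$ are the Specht modules $S^{\la^+}$ and $S^{\mu^+}$ (cf.\ \cite[\S6.3]{Gr}). The module $\nabla(\la^+)$ is a quotient of $(\kk^n)^{\otimes n}$, and so it is generated by its $(1^n)$-weight space. Restriction to this weight space is therefore an injection
\[
\Hom_{\GL_n}(\nabla(\la^+),\nabla(\mu^+))\hookrightarrow\Hom_{S_n}(S^{\la^+},S^{\mu^+}),
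\]
and the corollary follows.\qed

\end{document}
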